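\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bF}{\mathbf F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Wr}{Wr}

\title[Jet ampleness in polynomial degree]{Jets of minimal order and polynomial degree bounds for the Diverio--Trapani problem}
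\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{invariant jet differential, Demailly--Semple tower, complete intersection, slanted vector field, Schur power, ample vector bundle}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be a general complete intersection of codimension $c<N$, and put $k=\lceil N/c\rceil-1$. Below order $k$, the variety $X$ has no jet differentials. We prove that $X$ is almost $k$-jet ample as soon as its degrees satisfy
\[
 d_1,\ldots,d_c\geqslant17(k+1)^2N^3 .
\]
In particular, degree $17N^5$ suffices in every codimension. This gives a polynomial bound in Deng's form of the Diverio--Trapani conjecture, for which his bound exceeds $N^N$. In the same degrees, $\bigwedge^p\Omega_X$ is ample throughout the optimal range $k\leqslant p\leqslant\dim X$. We also treat arbitrary Schur powers, and we show that the codimension of the exceptional parameters grows linearly with the degree. The proof constructs a jet differential on a whole linear family of complete intersections, with small degree in the parameters of the family. That degree bounds multiplicities at special points of the members, and slanted vector fields with base twist $\OO_{\PP^N}(2k)$ then remove the base locus.
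\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Historical setting}
Jet differentials with a negative twist are differential equations satisfied by all entire curves in a projective manifold \cite{Demailly}. Their usefulness depends on their common zeros. For a smooth complete intersection
\[
 X\subset\PP^N,\qquad n=\dim X\geqslant1,\qquad c=N-n\geqslant1,
\]
Diverio \cite{Diverio} showed that there are no nonzero jet differentials of positive weight and of order less than $n/c$. Diverio and Trapani \cite{DT} conjectured that, for general $X$ of large multidegree, the bundles of invariant jet differentials are ample as soon as the order reaches $n/c$. For $c\geqslant n$ this contains Debarre's conjecture on the cotangent bundle \cite{Debarre}. For $c=1$ it refines Kobayashi's conjecture.

Debarre's conjecture was proved by Xie \cite{Xie} and by Brotbek--Darondeau \cite{BD}. Kobayashi's conjecture in large degree is due to Siu \cite{Siu15} and Brotbek \cite{Brotbek17}. Deng \cite{Deng} obtained the following form of the Diverio--Trapani conjecture in every codimension. Call $X$ \emph{almost $\ell$-jet ample} if
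\begin{equation}\label{eq:almost}
 \mathbf B_+\bigl(\OO_{X_\ell}(1)\bigr)\subset X_\ell^{\mathrm{sing}},
\end{equation}
where $X_\ell$ is the $\ell$-th stage of the Demailly--Semple tower, $X_\ell^{\mathrm{sing}}$ is its locus of singular jets, and $\mathbf B_+$ denotes the augmented base locus. Deng proved almost $\ell$-jet ampleness for $\ell\geqslant n/c$, with an explicit degree bound larger than $N^N$. Etesse \cite{Etesse} used related methods to prove ampleness of Schur powers of $\Omega_X$, again in degrees at least exponential in $N$.

Polynomial bounds have been obtained at the price of a larger order or a larger codimension. B\'erczi--Kirwan \cite{BK}, and later Cadorel \cite{Cadorel}, proved hyperbolicity of general hypersurfaces of polynomial degree using jets of order about $2n$. Coskun--Riedl \cite{CR} proved ampleness of $\Omega_X$ in polynomial degree when $c\geqslant2n-1$. More recently, Guo--Hou--Xie \cite{GHX} reached the sharp degree for hyperbolicity of almost every hypersurface of large dimension, by a method that does not use jet differentials. The question considered here is whether polynomial degrees suffice for \eqref{eq:almost} at the minimal order, in every codimension. We show that they do.

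Throughout, the ground field is $\CC$. A property holds for a \emph{general} complete intersection if it holds on a nonempty Zariski-open subset of
\[
 S=\bigoplus_{i=1}^cH^0\bigl(\PP^N,\OO(d_i)\bigr).
\]
For $F\in S$ we write $X_F=\{F=0\}$. We denote by $S^{\mathrm{sm}}$ the set of $F$ for which $X_F$ is smooth of dimension $n$.

\subsection{What must be changed at the minimal order}
Siu's method \cite{Siu04,DMR} differentiates a jet differential along vector fields on the universal jet space. Each derivative uses up part of the negative twist, so one needs an upper bound for the order of vanishing. Over a general point of $X$, the weighted degree provides such a bound. Brotbek \cite{Brotbek14} applied this method to complete intersections. Over a special point, however, the coefficients of the differential may themselves vanish to high order.

The Grassmannian technique of Riedl--Yang \cite{RY} handles special points by realizing $X$ as a linear section of a variety of about twice its dimension. This accounts for the factor two in the polynomial results above, and Diverio's vanishing rules it out at the minimal order.

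We keep the dimension fixed and let $X$ move in a linear family. If the family has at least $N$ parameters, the special points of its members sweep out a dense subset of $\PP^N$. We can therefore fix a general point of $\PP^N$ and measure multiplicities only in the parameters and the jet variables. The main point is that the degree of the differential in the parameters, per unit of weight, can be bounded independently of the $d_i$, while its negative twist grows linearly with them.

\subsection{The key nonvanishing theorem}
It is convenient to treat jets of curves and tangent planes together. Let $A$ be a local $\CC$-algebra of finite dimension
\[
 \kappa=k+1\geqslant2,
\]
with maximal ideal $\fa$. Write
\[
 \pi:J_A(X)=\operatorname{Hom}(\Spec A,X)\longrightarrow X
\]
for the space of $A$-points of $X$ in the sense of Weil. A jet $\gamma\in J_A(X)$ is \emph{regular} if it is a closed embedding. An \emph{$A$-differential of type $(m,t)$} is a section $\sigma$ of $\pi^*\OO(-t)$ over $J_A(X)$ such that
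\begin{equation}\label{eq:invariance}
 \sigma(\alpha\cdot\gamma)=\det(\alpha)^m\sigma(\gamma)
 \qquad(\alpha\in\Aut A).
\end{equation}
Here $(\alpha\cdot\gamma)^*=\alpha\circ\gamma^*$, and the determinant is that of $\alpha$ as a linear map of $A$.

\begin{theorem}[Key nonvanishing]\label{thm:key}
Assume that $\dim\fa/\fa^2\leqslant n$ and $c\kappa\geqslant N$. Let $\tau\geqslant1$ and $r\geqslant0$ be integers, and suppose that
\begin{equation}\label{eq:degree}
 d_1,\ldots,d_c\geqslant c(\kappa N+r)(\tau+4c\kappa^3).
\end{equation}
Then there is a Zariski-closed subset $\Sigma\subset S$ of codimension greater than $r$ with the following property. For every $F\in S^{\mathrm{sm}}\setminus\Sigma$ and every regular $\gamma\in J_A(X_F)$, there is an $A$-differential on $X_F$ of some type $(m,t)$, with $m\geqslant1$ and $t\geqslant\tau m$, that does not vanish at $\gamma$.
\end{theorem}

\subsection{Main statements}
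In this subsection we take the minimal order
\[
 k=\lceil n/c\rceil,\qquad \kappa=k+1=\lceil N/c\rceil .
\]

\begin{theorem}[Almost jet ampleness in polynomial degree]\label{thm:main}
If $d_1,\ldots,d_c\geqslant17\kappa^2N^3$, then a general complete intersection of multidegree $(d_1,\ldots,d_c)$ in $\PP^N$ is almost $\ell$-jet ample for every $\ell\geqslant k$.
\end{theorem}

\begin{theorem}[Ample Schur powers]\label{thm:schur}
Let $X\subset\PP^N$ be a general complete intersection of multidegree $(d_1,\ldots,d_c)$.
\begin{enumerate}
\item If all $d_i\geqslant17\kappa^2N^3$, then $\bigwedge^p\Omega_X$ is ample for $k\leqslant p\leqslant n$.
\item Let $\lambda=(\lambda_1\geqslant\cdots\geqslant\lambda_n\geqslant0)$ be a partition with $\lambda_k>0$. If all
\[
 d_i\geqslant16\kappa^2N^3+2N^2\bigl\lceil2|\lambda|/\lambda_k\bigr\rceil,
\]
then the Schur power $S^\lambda\Omega_X$ is ample.
\end{enumerate}
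\end{theorem}

\begin{corollary}[Size of the exceptional locus]\label{cor:codim}
Suppose that $d=\min_id_i\geqslant17\kappa^2N^3$. The Zariski closure of the set of $F\in S^{\mathrm{sm}}$ for which $X_F$ is not almost $k$-jet ample has codimension greater than
\[
 \frac{d}{17\kappa N^2}-\kappa N .
\]
\end{corollary}

\begin{remark}[Sharpness and scope]
The order in Theorem~\ref{thm:main} is optimal by \cite{Diverio}. The condition $\lambda_k>0$ is also optimal. Indeed, if $\lambda\neq0$ and $\lambda_k=0$, the theorem of Br\"uckmann--Rackwitz \cite{BR} gives $H^0(X,S^{m\lambda}\Omega_X)=0$ for all $m\geqslant1$.

The qualitative parts of Theorems~\ref{thm:main} and~\ref{thm:schur} are due to Deng and Etesse; our contribution is the polynomial bound. We do not claim that its exponent is optimal. As in \cite{Deng}, positivity is asserted away from the singular jets, and we do not prove ampleness of the full bundles of invariant jet differentials of order at least two.
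\end{remark}

\subsection{Proof strategy}
Section~\ref{sec:inputs} fixes notation and states the external inputs. Section~\ref{sec:chern} estimates intersection numbers on a linear family; this is where the hypothesis $c\kappa\geqslant N$ is used. Section~\ref{sec:first} deduces the existence of a differential with large negative twist and small degree in the parameters. Section~\ref{sec:fields} constructs the slanted vector fields. Section~\ref{sec:multiplicity} proves two multiplicity estimates: a lower bound at any base point, and an upper bound from the degree. They are incompatible, and Section~\ref{sec:proofs} derives the main statements. Section~\ref{sec:constants} comments on the constants.

\section{Artinian jets and external inputs}\label{sec:inputs}

From now until the end of the proof of Theorem~\ref{thm:key}, we keep its hypotheses.

\subsection{The universal jet space}
We have $\fa^\kappa=0$. Fix a basis $e_0,\ldots,e_k$ of $A$ such that
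\begin{equation}\label{eq:basis}
 \fa^j\subset\langle e_j,\ldots,e_k\rangle\qquad(0\leqslant j\leqslant k).
\end{equation}
If $X$ is smooth of dimension $n$ at $x$, local coordinates identify the fiber $J_A(X)_x$ with the affine space $\fa^{\oplus n}$. The regular jets form a dense open subset of it. Put
\[
 \cJ=\bigl\{(F,\gamma)\in S\times J_A(\PP^N):
 \gamma^*F=0,\ \ \rk dF=c\text{ at }\pi(\gamma)\bigr\}.
\]
The pairs $(F,x)$ with $F(x)=0$ and $\rk dF_x=c$ form an open subset of a vector bundle over $\PP^N$. The space $\cJ$ is a bundle of affine spaces over this open set. Hence $\cJ$ and its fibers $\cJ_x$ over $\PP^N$ are smooth and irreducible.

Every regular $\gamma\in J_A(\PP^N)$ occurs in $\cJ$. Indeed, $\ker\gamma^*$ contains $\fm_x^\kappa$, and it contains $c$ elements with independent differentials because $\dim\fa/\fa^2\leqslant n$. These elements may therefore be chosen to be polynomials of degree at most $k$.

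Let $R_{m,t}$ be the space of sections of $\pi^*\OO(-t)$ over $\cJ$ that satisfy \eqref{eq:invariance}. For $F\in S^{\mathrm{sm}}$, they restrict to $A$-differentials of type $(m,t)$ on $X_F$. Define the \emph{base set}
\begin{equation}\label{eq:bad}
 \mathfrak B=\bigl\{(F,\gamma)\in\cJ:\gamma\text{ is regular, and }R_{m,t}
 \text{ vanishes there for all }m\geqslant1,\ t\geqslant\tau m\bigr\}.
\end{equation}
It is locally closed and invariant under $\mathrm{GL}_{N+1}$.

\subsection{Wronskians}
Let $\gamma$ be a jet at $x\in\PP^N$, and let $s$ be a local frame of $\OO(\kappa)$ at $x$. For $s_0,\ldots,s_k\in H^0(\PP^N,\OO(\kappa))$, set
\[
 \Wr(s_0,\ldots,s_k)(\gamma)
 =\det\bigl(\gamma^*(s_0/s),\ldots,\gamma^*(s_k/s)\bigr)\,s(x)^{\otimes\kappa},
\]
the determinant being taken in the basis $(e_j)$. Multiplication by a unit $a\in A$ has determinant $(a\bmod\fa)^\kappa$. Thus this expression is independent of $s$. It defines a section of $\pi^*\OO(\kappa^2)$ on all of $J_A(\PP^N)$, which satisfies \eqref{eq:invariance} with $m=1$. For $A=\CC[z]/(z^\kappa)$ these are, up to a constant, the Wronskians used in \cite{Brotbek17}. We fix a Hermitian metric on $\OO(1)$ and write $\|\Wr(\gamma)\|$ for the largest norm of a Wronskian of monomials.

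\subsection{The Demailly--Semple tower}
We use the following facts from \cite[Sections~5--6]{Demailly}. Let $X$ be a projective manifold, and let $\pi_\ell:X_\ell\to X$ be its Demailly--Semple tower.
\begin{enumerate}
\item[(D1)] Every point of $X_\ell\setminus X_\ell^{\mathrm{sing}}$ is the lift of a regular $\ell$-jet of a curve. An invariant jet differential of order at most $\ell$ and weight $w$ defines a section of $\OO_{X_\ell}(w)$. This section vanishes at the lift of a regular jet exactly when the differential vanishes at that jet.
\item[(D2)] There are an integer $a\geqslant1$ and an effective divisor $\Gamma$ supported in $X_\ell^{\mathrm{sing}}$ such that $\OO_{X_\ell}(a)(-\Gamma)$ is $\pi_\ell$-ample.
\end{enumerate}

\subsection{Positivity inputs}

\begin{theorem}[Siu; see {\cite[Theorem~2.2.15]{Laz}}]\label{thm:Siu}
Let $P,Q$ be nef divisors on an irreducible projective variety of dimension $D$. If $P^D>D\,P^{D-1}\cdot Q$, then $P-Q$ is big.
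\end{theorem}

\begin{theorem}[Fulton--Lazarsfeld; see \cite{FL} and {\cite[Chapter~8]{Laz}}]\label{thm:FL}
Let $G$ be a globally generated vector bundle on a projective variety. Every product of Schur polynomials in the Chern classes of $G$ and of nef divisor classes, of top degree, is nonnegative.
\end{theorem}

The only Schur polynomials needed are $c_s(G)$ and $c_1(G)c_{s-1}(G)-c_s(G)$, for $s\geqslant1$. The latter is zero when $s=1$.

\section{Chern numbers of a linear family}\label{sec:chern}

\subsection{A compactification of the regular jets}
A regular jet determines its base point and its image, a subscheme of length $\kappa$. Let $W$ be a smooth projective desingularization of the closure of all these pairs in $\PP^N\times\Hilb^\kappa(\PP^N)$. Then $W$ is irreducible and
\[
 \dim W\leqslant\dim J_A(\PP^N)=\kappa N .
\]
Let $h$ be the pullback to $W$ of the hyperplane class of $\PP^N$. Let $\mathcal Z\subset W\times\PP^N$ be the universal subscheme, and put
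\[
 E_d=\mathrm{pr}_{W*}\bigl(\OO_{\mathcal Z}\otimes\mathrm{pr}_2^*\OO(d)\bigr).
\]
This is a vector bundle of rank $\kappa$. It is generated by $H^0(\PP^N,\OO(d))$ for $d\geqslant k$.

The scheme $\mathcal Z$ is supported on the graph of $W\to\PP^N$. Filtering $\OO_{\mathcal Z}$ by the powers of the ideal of this graph gives
\begin{equation}\label{eq:Kclass}
 [E_d]=\bigl[E_\kappa\otimes\OO_W((d-\kappa)h)\bigr]
\end{equation}
in the Grothendieck group of the smooth variety $W$.

The line bundle $\det E_\kappa$ is the pullback of an ample bundle on the Hilbert scheme, namely the Pl\"ucker bundle in degree $\kappa$. At a regular jet based at $x$, the basis $(e_j)$ identifies its fiber with $\OO(\kappa^2)_x$. Under this identification, the Pl\"ucker coordinates are the Wronskians.

\subsection{The linear family}
Put $q=N+r$. A tuple $\bF=(F^0,\ldots,F^q)\in S^{q+1}$ defines equations
\[
 F_u=u_0F^0+\cdots+u_qF^q,\qquad u\in\PP^q,
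\]
and hence a section of $\bigoplus_iE_{d_i}\boxtimes\OO_{\PP^q}(1)$. Denote its zero scheme by $\cY_{\bF}\subset W\times\PP^q$. These sections generate the bundle. The universal zero scheme
\[
 \cY\subset S^{q+1}\times W\times\PP^q
\]
is therefore a vector bundle over $W\times\PP^q$, and so is smooth and irreducible.

The projection $\cY\to S^{q+1}$ is projective. It is dominant, since every smooth $X_{F^0}$ contains a copy of $\Spec A$. For general $\bF$, the fiber $\cY_{\bF}$ is thus smooth of pure dimension
\begin{equation}\label{eq:D}
 D=\dim W+q-c\kappa\leqslant\kappa N+r.
\end{equation}
It dominates $\PP^q$, so $D\geqslant1$. Set
\[
 G=E_\kappa\boxtimes\OO_{\PP^q}(1),\qquad
 \Theta=c_1(G),\qquad
 \delta_i=d_i-\kappa,\qquad\delta=\min_i\delta_i .
\]

\begin{proposition}[Numerical estimate]\label{prop:numerical}
For general $\bF$, one has $\Theta^D\cdot\cY_{\bF}>0$ and
\[
 \Theta^{D-1}h\cdot\cY_{\bF}\leqslant\frac c\delta\,\Theta^D\cdot\cY_{\bF}.
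\]
\end{proposition}

\begin{proof}
The class $\Theta$ is pulled back from an ample class on $\Hilb^\kappa(\PP^N)\times\PP^q$. The map from $W$ to the Hilbert scheme is injective on a dense open subset. Since $\cY$ is irreducible, every component of a general $\cY_{\bF}$ meets the preimage of this subset. This proves the first assertion.

By \eqref{eq:Kclass},
\[
 [\cY_{\bF}]=\prod_{i=1}^cc_\kappa\bigl(G\otimes\OO(\delta_ih)\bigr)
 =\sum_{j\in\{0,\ldots,\kappa\}^c}\omega_j,
 \qquad
 \omega_j=h^{|j|}\prod_{i=1}^c\delta_i^{j_i}c_{\kappa-j_i}(G).
\]
Put $a_j=\Theta^D\omega_j$ and $b_j=\Theta^{D-1}h\,\omega_j$. These numbers are nonnegative by Theorem~\ref{thm:FL}.

If $|j|\geqslant N$, then $b_j=0$, because $h^{N+1}=0$. If $|j|<N$, the hypothesis $N\leqslant c\kappa$ provides an index $i$ with $s=\kappa-j_i\geqslant1$. Let $j^+$ be obtained from $j$ by increasing $j_i$ by one. Theorem~\ref{thm:FL}, applied with the factor $\Theta c_{s-1}(G)-c_s(G)$, gives
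\[
 b_j\leqslant a_{j^+}/\delta_i\leqslant a_{j^+}/\delta .
\]
A given multi-index equals $j^+$ for at most $c$ values of $j$. Summing over $j$ proves the inequality.
\end{proof}

\section{A negatively twisted differential on the family}\label{sec:first}

Put
\begin{equation}\label{eq:T}
 T=\tau+3c\kappa^3 .
\end{equation}
We use the affine chart $u_0=1$ of $\PP^q$. Consider the smooth irreducible variety
\[
 \cK=\cJ\times S^q\times\CC^q
\]
and the morphism
\begin{equation}\label{eq:rho}
 \rho:\cK\to S^{q+1},\qquad
 \rho\bigl((F,\gamma),F^1,\ldots,F^q,u\bigr)
 =\Bigl(F-\sum_{a=1}^qu_aF^a,\ F^1,\ldots,F^q\Bigr).
\end{equation}
Thus $\rho^{-1}(\bF)$ is the space of pairs $(u,\gamma)$ with $(F_u,\gamma)\in\cJ$.

\begin{proposition}[Existence with bounded parameter degree]\label{prop:existence}
There are an integer $m\geqslant1$ and a nonzero section $\sigma$ of $\pi^*\OO(-(T-\kappa^2)m)$ over $\cK$ that satisfies \eqref{eq:invariance} and
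\begin{equation}\label{eq:growth}
 \|\sigma\|\leqslant C\,(1+|u|)^{\kappa m}\,\|\Wr(\gamma)\|^m .
\end{equation}
The constant $C$ is uniform as $\bF=\rho(\cdot)$ ranges over any compact subset of $S^{q+1}$.
\end{proposition}

\begin{proof}
By \eqref{eq:degree} and \eqref{eq:D},
\[
 \delta\geqslant c(\kappa N+r)(T+c\kappa^3)-\kappa>cDT .
\]
Proposition~\ref{prop:numerical} then gives
\[
 \Theta^D\cdot\cY_{\bF}>D\,\Theta^{D-1}(Th)\cdot\cY_{\bF}
\]
for general $\bF$. This inequality holds on at least one connected component of the smooth variety $\cY_{\bF}$. By Theorem~\ref{thm:Siu}, some positive power of
\[
 \mathcal L=\bigl(\det E_\kappa\otimes\OO_W(-Th)\bigr)\boxtimes\OO_{\PP^q}(\kappa)
\]
has a nonzero section on $\cY_{\bF}$.

Choose $\bF$ outside countably many proper closed subsets, so that for every $m$ the direct image of $\mathcal L^m$ from $\cY$ is locally free at $\bF$ and commutes with base change there. One of these direct images is then nonzero. Since $S^{q+1}$ is affine, we obtain
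\[
 0\neq\sigma_0\in H^0(\cY,\mathcal L^m)
\]
for some $m\geqslant1$.

Sending a regular jet to its image defines a rational map $\cK\dashrightarrow\cY$ over $S^{q+1}$. It is dominant, because every regular jet occurs in $\cJ$ and the rank condition defining $\cJ$ is open. Let $\sigma$ be the pullback of $\sigma_0$. Under the identification of Section~\ref{sec:chern}, it is a nonzero rational section of $\pi^*\OO((\kappa^2-T)m)$ satisfying \eqref{eq:invariance}.

Give $\det E_\kappa$ the metric defined by its Pl\"ucker coordinates. Since $\cY\to S^{q+1}$ is proper, the norm of $\sigma_0$ is bounded over compact subsets of $S^{q+1}$. This is \eqref{eq:growth} on the domain of $\sigma$. The right-hand side is locally bounded on the smooth variety $\cK$. Hence $\sigma$ is regular on $\cK$, and \eqref{eq:growth} holds everywhere.
\end{proof}

\section{Slanted vector fields with twist \texorpdfstring{$\OO_{\PP^N}(2k)$}{O(2k)}}\label{sec:fields}

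Slanted vector fields originate in the work of Clemens, Ein and Voisin. Their jet versions were developed by Siu \cite{Siu04}, P\u aun \cite{Paun}, Merker \cite{Merker} and Darondeau \cite{Darondeau}; the last obtained a pole order linear in $k$. We need fields that fix the base point, commute with $\Aut A$, and preserve several equations at once. For two-jets and two plane curves, such fields appear in Hou--Wang--Xie \cite[Section~5]{HWX}. As there, one motion of the jet is compensated in each equation, and the remaining Taylor terms are absorbed by difference fields.

\subsection{Lifting Taylor data}
Use homogeneous coordinates $(x,y)$ on $\PP^N\times\PP^N$, and let $I$ be the ideal of the diagonal. The first factor records the base point.

\begin{lemma}\label{lem:Taylor}
For $d\geqslant k$, the restriction map
\[
 H^0\bigl(\OO(2k,d)\bigr)\longrightarrow H^0\bigl((\OO/I^\kappa)(2k,d)\bigr)
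\]
is surjective. Moreover, the vector bundle $\mathrm{pr}_{1*}\bigl((I/I^\kappa)(2k,1)\bigr)$ is globally generated.
\end{lemma}

\begin{proof}
We have $I^s/I^{s+1}=S^s\Omega_{\PP^N}$. For the first assertion, it suffices to show that
\[
 H^0\bigl(I^s(2k,d)\bigr)\longrightarrow H^0\bigl(S^s\Omega_{\PP^N}(2k+d)\bigr)
\]
is onto for $0\leqslant s\leqslant k$. This map is $\mathrm{GL}_{N+1}$-equivariant, and it does not kill
\[
 (x_0y_1-x_1y_0)^s\,x_0^{2k-s}y_0^{d-s}.
\]
Its target is irreducible by the Borel--Weil theorem, so it is onto.

The bundle in the second assertion is filtered with quotients $S^s\Omega_{\PP^N}(2k+1)$, $1\leqslant s\leqslant k$. The bundle $\Omega_{\PP^N}$ is $2$-regular, so $S^s\Omega_{\PP^N}$ is $2s$-regular \cite[Section~1.8]{Laz}. Each quotient is therefore globally generated and has vanishing $H^1$. These two properties pass to extensions.
\end{proof}

\subsection{The two families of fields}
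Represent a jet $\gamma$ by a vector $\widetilde\gamma\in A^{N+1}$, defined up to a unit of $A$.

Let $\xi=(\xi_0,\ldots,\xi_N)$ with $\xi_l\in H^0((I/I^\kappa)(2k,1))$. For a form $P(y)$ of degree $d_i$, put
\[
 \xi P=\sum_l\xi_l\,\frac{\partial P}{\partial y_l}
 \in H^0\bigl((\OO/I^\kappa)(2k,d_i)\bigr).
\]
By Lemma~\ref{lem:Taylor}, we can lift $\xi P$ to a form $\Phi_\xi(P)(x,y)$ of bidegree $(2k,d_i)$, depending linearly on $P$. At a point $(F,\gamma)$ over $x$, define
\begin{equation}\label{eq:field1}
 \dot{\widetilde\gamma}=\xi(x,\widetilde\gamma),\qquad
 \dot F_i=-\Phi_\xi(F_i)(x,\cdot)\quad(1\leqslant i\leqslant c).
\end{equation}
The evaluation of $\xi$ makes sense because $\fa^\kappa=0$. It is homogeneous of degree one in $\widetilde\gamma$, so \eqref{eq:field1} is independent of the representative. Its components lie in $\fa$, so the base point is fixed. The variation of $F_i(\widetilde\gamma)$ is
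\[
 \bigl(\xi F_i-\Phi_\xi(F_i)\bigr)(x,\widetilde\gamma)=0 .
\]

The second family consists of the difference fields. For an index $i$ and a section $Q\in H^0(I^\kappa(2k,d_i))$, put
\begin{equation}\label{eq:field2}
 \dot{\widetilde\gamma}=0,\qquad\dot F_i=Q(x,\cdot),\qquad\dot F_j=0\quad(j\neq i).
\end{equation}
Here $Q(x,\widetilde\gamma)=0$, so the equations are again preserved.

Both families are global vector fields on $\cJ$ with values in $\pi^*\OO(2k)$. They are tangent to the fibers $\cJ_x$ and commute with $\Aut A$.

\begin{proposition}[Generation at regular jets]\label{prop:generation}
If $(F,\gamma)\in\cJ_x$ and $\gamma$ is regular, then the fields \eqref{eq:field1} and \eqref{eq:field2} span the tangent space of $\cJ_x$ at $(F,\gamma)$.
\end{proposition}

\begin{proof}
A tangent vector is represented by $H\in S$ and $v\in\fa^{\oplus(N+1)}$ with
\[
 H(\widetilde\gamma)+dF_{\widetilde\gamma}(v)=0 .
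\]
Since $\gamma^*:\OO_{\PP^N,x}\to A$ is onto, there is a tuple $\xi$ of germs in $\fm_x\OO(1)$ with $\xi(\widetilde\gamma)=v$. The components of $H+\xi F$ then lie in $\ker\gamma^*$.

The Jacobian matrix of $F$ has rank $c$ at $x$, so it has a right inverse over the local ring. Hence $H+\xi F=\xi'F$ for some tuple $\xi'$ with components in $(\ker\gamma^*)\OO(1)$. Replacing $\xi$ by $\xi-\xi'$, we obtain
\[
 \xi(\widetilde\gamma)=v,\qquad \xi F=-H .
\]

By Lemma~\ref{lem:Taylor}, the class of $\xi$ modulo $\fm_x^\kappa$ is the value at $x$ of a global tuple. The corresponding field \eqref{eq:field1} has jet component $v$, and its parameter component is congruent to $H$ modulo $\fm_x^\kappa$.

It remains to produce the forms vanishing to order $\kappa$ at $x$. Such a form lies in the $\kappa$-th power of the ideal generated by the linear forms $x_ay_b-x_by_a$. Since $\kappa\leqslant2k$, it is the value at $x$ of a section of $I^\kappa(2k,d_i)$. The fields \eqref{eq:field2} therefore supply the remainder.
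\end{proof}

\section{The two multiplicity estimates}\label{sec:multiplicity}

Fix $m$ and $\sigma$ as in Proposition~\ref{prop:existence}. For $x\in\PP^N$, put $\cK_x=\cJ_x\times S^q\times\CC^q$. After trivializing $\OO(1)_x$, we regard $\sigma|_{\cK_x}$ as a regular function.

\subsection{The lower bound from differentiation}

\begin{lemma}\label{lem:lower}
Let $p\in\mathfrak B\cap\cJ_x$. At every point of $\{p\}\times S^q\times\CC^q$, the function $\sigma|_{\cK_x}$ vanishes to order greater than
\[
 \nu_0=\frac{(T-\kappa^2-\tau)m}{2k}.
\]
\end{lemma}

\begin{proof}
Put $t=(T-\kappa^2)m$. The fields of Section~\ref{sec:fields} annihilate functions pulled back from $\PP^N$, so they act on sections of $\pi^*\OO(-t)$. Since they commute with $\Aut A$, each of them maps $R_{m,t}$ to $R_{m,t-2k}$.

Suppose that $\omega\in R_{m,t}$ and that $\omega|_{\cJ_x}$ has finite order $\nu$ at $p$. By Proposition~\ref{prop:generation}, some $\nu$-fold derivative of $\omega$ along these fields is nonzero at $p$. This derivative lies in $R_{m,t-2k\nu}$. Definition \eqref{eq:bad} forces $t-2k\nu<\tau m$, that is, $\nu>\nu_0$.

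For each fixed point of $S^q\times\CC^q$, the restriction of $\sigma$ to $\cJ$ belongs to $R_{m,t}$. Expand $\sigma|_{\cK_x}$ in local coordinates on $\cJ_x$ centered at $p$. The coefficients of degree at most $\nu_0$ vanish identically on $S^q\times\CC^q$, which proves the lemma.
\end{proof}

\subsection{The upper bound from the parameter degree}
For $\bF\in S^{q+1}$, put $\cK_{x,\bF}=\cK_x\cap\rho^{-1}(\bF)$. This is a bundle of affine spaces over an open subset of the affine space
\[
 \Lambda=\{u\in\CC^q:F_u(x)=0\}.
\]
It is therefore smooth and irreducible whenever it is nonempty.

\begin{lemma}\label{lem:upper}
If $\sigma|_{\cK_{x,\bF}}$ is not identically zero, then its order at every point is at most
\[
 \nu_1=m\Bigl(\kappa+\frac{(2c+1)k\kappa}2\Bigr).
\]
\end{lemma}

\begin{proof}
Fix $(u^0,\gamma^0)\in\cK_{x,\bF}$. Choose affine coordinates $(y,z)\in\CC^n\times\CC^c$ centered at $x$. For $u\in\Lambda$, write
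\[
 F_u(y,z)=Mz+M'y+Q(y,z),
\]
where $Q$ has order at least two. We choose the coordinates so that $\Delta=\det M$ is nonzero at $u^0$.

Substitute $y=\Delta^2\eta$ and $z=\Delta\zeta$. Where $\Delta\neq0$, the equations become
\[
 \zeta+\adj(M)M'\eta+\Delta^{-2}\adj(M)\,Q(\Delta^2\eta,\Delta\zeta)=0 .
\]
The last term has order at least two in $(\eta,\zeta)$, and its coefficients are polynomials in those of $F_u$. Solving recursively gives
\[
 z=\sum_{|\alpha|\geqslant1}p_\alpha\,\eta^\alpha,
\]
where each $p_\alpha$ is a universal polynomial in the coefficients of $F_u$.

The quotient $p_\alpha/\Delta^{2|\alpha|}$ is a Taylor coefficient of the implicit function $z(y)$. It is unchanged when $F_u$ is multiplied by a scalar. Since $\Delta$ is homogeneous of degree $c$ in the coefficients, $p_\alpha$ is homogeneous of degree $2c|\alpha|$. In particular,
\[
 \deg_up_\alpha\leqslant2c|\alpha| .
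\]
The same bound holds for the coefficients of $y=\Delta^2\eta$. It therefore holds for the coefficient of $\eta^\alpha$ in any fixed polynomial in $(y,z)$.

Now take $\eta\in\fa^{\oplus n}$. The formulas above identify $\{u\in\Lambda:\Delta\neq0\}\times\fa^{\oplus n}$ with an open neighborhood of $(u^0,\gamma^0)$ in $\cK_{x,\bF}$. By \eqref{eq:basis}, the $e_j$-coordinate of $\gamma^*s$, for a polynomial $s(y,z)$, involves only terms with $|\alpha|\leqslant j$. It is thus a polynomial of total degree at most $(2c+1)j$ on the affine space $\Lambda\times\fa^{\oplus n}$. Every Wronskian consequently has degree at most
\[
 (2c+1)(0+1+\cdots+k)=\frac{(2c+1)k\kappa}2 .
\]

By \eqref{eq:growth}, we have $|\sigma|\leqslant C'(1+|u|+|\eta|)^{\nu_1}$ on $\{\Delta\neq0\}$. Hence $\sigma$ extends to a polynomial of degree at most $\nu_1$ on $\Lambda\times\fa^{\oplus n}$. This polynomial is nonzero because $\cK_{x,\bF}$ is irreducible. Its order at any point is at most its degree.
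\end{proof}

The choice \eqref{eq:T} makes the two estimates incompatible. Indeed,
\[
 3c\kappa^2\geqslant2ck^2+k^2+3k+1=\kappa+2k+(2c+1)k^2 .
\]
Multiplying by $\kappa$ gives $T-\kappa^2-\tau\geqslant2k\kappa+(2c+1)k^2\kappa$, which is the inequality
\begin{equation}\label{eq:compare}
 \nu_0\geqslant\nu_1 .
\end{equation}

\section{Proofs of the main statements}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $\Sigma$ be the closure of the image of $\mathfrak B$ in $S$. By \eqref{eq:bad}, the required differentials exist for every $F\in S^{\mathrm{sm}}\setminus\Sigma$. Suppose, for a contradiction, that $\Sigma$ has codimension at most $r$.

Choose $x\in\PP^N$ such that $\sigma|_{\cK_x}\not\equiv0$. The image of $\mathfrak B$ in $S\times\PP^N$ is constructible, $\mathrm{GL}_{N+1}$-invariant, and of dimension at least $\dim S-r$. Its fiber $B\subset S$ over $x$ therefore has codimension at most $N+r=q$.

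Take a smooth irreducible locally closed subset $B_0\subset B$ of codimension at most $q$, and consider
\[
 \beta:B_0\times S^q\times\CC^q\to S^{q+1},\qquad
 (F,F^1,\ldots,F^q,u)\mapsto\Bigl(F-\sum_au_aF^a,\ F^1,\ldots,F^q\Bigr).
\]
Choose $F\in B_0$ and vectors $F^1,\ldots,F^q$ spanning $S/T_FB_0$. At this point, with $u=0$, the differential of $\beta$ is surjective. Thus $\beta$ is dominant.

The image of $\beta$ is contained in $\rho(\cK_x)$, so $\rho|_{\cK_x}$ is also dominant. Since $\cK_x$ is irreducible, the image of $\{\sigma\neq0\}\cap\cK_x$ contains a dense open subset of $S^{q+1}$. Choose $\bF$ in this subset and in the image of $\beta$.

Then $\sigma|_{\cK_{x,\bF}}\not\equiv0$, and $\cK_{x,\bF}$ contains a point $(u,\gamma)$ with $(F_u,\gamma)\in\mathfrak B$. Restriction to a submanifold cannot decrease the order of vanishing. Lemmas~\ref{lem:lower} and~\ref{lem:upper} therefore give
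\[
 \nu_0<\ord_{(u,\gamma)}\bigl(\sigma|_{\cK_{x,\bF}}\bigr)\leqslant\nu_1 .
\]
This contradicts \eqref{eq:compare}.
\end{proof}

For the remaining proofs, let $k=\lceil n/c\rceil$. Then $1\leqslant k\leqslant n$ and $N\leqslant c\kappa\leqslant2N$. It follows that
\begin{equation}\label{eq:simplify}
 c(2N+4c\kappa^3)\leqslant2N^2+16\kappa N^2\leqslant17\kappa N^2 .
\end{equation}
Thus \eqref{eq:degree} holds with $\tau=2N$ whenever all $d_i\geqslant17\kappa N^2(\kappa N+r)$.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:codim}]
Put $d=\min_id_i$, and apply Theorem~\ref{thm:key} with
\[
 A=\CC[z]/(z^\kappa),\qquad\tau=2N,\qquad
 r=\Bigl\lfloor\frac d{17\kappa N^2}\Bigr\rfloor-\kappa N\geqslant0 .
\]
The set $\Sigma$ has codimension at least $r+1$. For both statements, it suffices to prove \eqref{eq:almost} for $X=X_F$, where $F\in S^{\mathrm{sm}}\setminus\Sigma$, and for all $\ell\geqslant k$.

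Here $\Aut A$ is the group of $k$-jets of reparametrizations $\varphi$, and the determinant character is $\varphi'(0)^{k\kappa/2}$. An $A$-differential of type $(m,t)$ is thus an invariant jet differential of order at most $k$ and weight $w=mk\kappa/2$, with values in $\OO_X(-t)$.

Let $p\in X_\ell\setminus X_\ell^{\mathrm{sing}}$. By Theorem~\ref{thm:key} and (D1), there are integers $w,t\geqslant1$ and an effective divisor
\[
 Z\in\bigl|\OO_{X_\ell}(w)\otimes\pi_\ell^*\OO_X(-t)\bigr|
\]
that does not contain $p$. With $a$ and $\Gamma$ as in (D2), we have
\[
 \OO_{X_\ell}(jw+a)\simeq
 \bigl(\OO_{X_\ell}(a)(-\Gamma)\otimes\pi_\ell^*\OO_X(jt)\bigr)
 \otimes\OO_{X_\ell}(jZ+\Gamma).
\]
For large $j$ the first factor is ample, and $p\notin\operatorname{Supp}(jZ+\Gamma)$. Hence $p\notin\mathbf B_+(\OO_{X_\ell}(1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schur}]
Apply Theorem~\ref{thm:key} with $r=0$ and
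\[
 A=\CC[z_1,\ldots,z_k]/(z_1,\ldots,z_k)^2 .
\]
For part (1), take $\lambda=(1^p)$ and $\tau=2N$, and use \eqref{eq:simplify}. For part (2), take $\tau=\lceil2|\lambda|/\lambda_k\rceil$, and use
\[
 c\kappa N(\tau+4c\kappa^3)\leqslant2N^2\tau+16\kappa^2N^3 .
\]
In both cases \eqref{eq:degree} holds and $\lambda_k\tau\geqslant2|\lambda|$. Now $J_A(X)=T_X^{\oplus k}$ and $\Aut A=\mathrm{GL}_k$. An $A$-differential of type $(m,t)$ gives a section of the $m$-th power of the Pl\"ucker bundle on the Grassmann bundle of tangent $k$-planes, twisted by $\OO_X(-t)$.

Let $f:C\to X$ be a nonconstant map from a smooth projective curve, and put $e=\deg f^*\OO_X(1)$. Let $\mu_1\leqslant\cdots\leqslant\mu_n$ be the Harder--Narasimhan slopes of $f^*\Omega_X$, repeated according to rank. Since $\Omega_X(2)$ is globally generated, all $\mu_i\geqslant-2e$. We claim that
\begin{equation}\label{eq:slopes}
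 \mu_1+\cdots+\mu_k\geqslant\tau e .
\end{equation}

Let $0=T_0\subset T_1\subset\cdots$ be the Harder--Narasimhan filtration of $f^*T_X$. Choose $j$ with $\rk T_j<k\leqslant\rk T_{j+1}$, and put $s=k-\rk T_j$. At some point of $C$, choose a $k$-plane lying between $T_j$ and $T_{j+1}$. Theorem~\ref{thm:key} gives a differential of type $(m,t)$, with $t\geqslant\tau m$, that is nonzero on this plane. Its restriction to all $k$-planes between $T_j$ and $T_{j+1}$ is a nonzero section of
\[
 (\det T_j^*)^{\otimes m}\otimes S^{(m^s)}(T_{j+1}/T_j)^*\otimes f^*\OO_X(-t).
\]
In characteristic zero, Schur powers and tensor products of semistable bundles on a curve are semistable. The displayed bundle is therefore semistable, of slope $m(\mu_1+\cdots+\mu_k)-te$. This slope must be nonnegative, which proves \eqref{eq:slopes}.

For the same reason, $S^\lambda f^*\Omega_X$ is filtered by semistable bundles of slopes $\sum_i\alpha_i\mu_i$, where $\alpha$ runs over weights of $S^\lambda$. These weights lie in the convex hull of the permutations of $\lambda$. Hence
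\[
 \mu_{\min}(S^\lambda f^*\Omega_X)\geqslant\sum_i\lambda_i\mu_i
 \geqslant\lambda_k\tau e-2(|\lambda|-k\lambda_k)e
 \geqslant2k\lambda_ke\geqslant e .
\]
Since $f$ was arbitrary, $S^\lambda\Omega_X\otimes\OO_X(-1)$ is nef. Thus $S^\lambda\Omega_X$ is ample.
\end{proof}

\section{Remarks on the explicit constants}\label{sec:constants}

The factors in \eqref{eq:degree} have separate origins. The factor $c(\kappa N+r)$ comes from Proposition~\ref{prop:numerical} and Siu's criterion. The term $c\kappa^3$ reflects the product of the pole order $2k$ and the degree bound of Lemma~\ref{lem:upper}. None of these estimates has been optimized, and we do not determine the least degree for which Theorem~\ref{thm:main} holds.

The linear growth in Corollary~\ref{cor:codim} is the correct order for fixed $N$, equal degrees $d$, and $n\geqslant2$. In that case, the smooth complete intersections containing a given line form a nonempty family of codimension $c(d+1)$. The lift of the line to $X_k$ avoids $X_k^{\mathrm{sing}}$, and $\OO_{X_k}(1)$ has degree $-2$ on it. No member of this family is almost $k$-jet ample.

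\end{document}
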